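\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}

\title{Concavity in the Dirichlet problem for nonlocal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cL$ be a stable operator of order $\alpha\in(0,2)$, possibly nonsymmetric or singular, and let $u$ solve $\cL u=1$ in a bounded convex set with zero complement data. We prove that $u^{1/\alpha}$ is concave. This settles conjectures of Kulczycki in all dimensions, and the exponent is optimal. The method also gives a Brunn--Minkowski inequality for the torsional rigidity, and it extends to variable right-hand sides, to the fractional $p$-Laplacian and to the parabolic problem. In contrast, the ground state of the fractional Laplacian on a convex set need not even have convex superlevel sets.
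\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$ be open, bounded and convex. Solutions of the classical Dirichlet problem
\[
-\Delta u=f\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega
\]
inherit the convexity of $\Omega$. If $f=1$, then $\sqrt u$ is concave \cite{ML,Kaw,Ken}. If $f\ge0$ and $f^\beta$ is concave for some $\beta\ge1$, then $u^{\beta/(1+2\beta)}$ is concave \cite{Ken}. The first eigenfunction is log-concave \cite{BL}. These facts are tied to inequalities of Brunn--Minkowski type, such as Borell's inequality for the torsional rigidity \cite{Bo85}.

This article determines which of these statements survive for the nonlocal problem
\begin{equation}\label{eq:D}
\cL u=f\quad\text{in }\Omega,\qquad u=0\quad\text{on }\complement\Omega,
\end{equation}
whose variational theory was set up by Felsinger, Kassmann and Voigt \cite{FKV}. We treat stable operators of order $\alpha\in(0,2)$. The model is
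\begin{equation}\label{eq:model}
\cL u(x)=\mathrm{p.v.}\int_{\R^d}(u(x)-u(y))\,k(x,y)\dd y,\qquad
k(x,y)=\frac{a\big(\frac{y-x}{|y-x|}\big)}{|x-y|^{d+\alpha}} .
\end{equation}
The function $a\ge0$ need not be even, continuous or positive, and it may be replaced by a measure. The precise definition is given in Section~\ref{sec:setup}.

Write $u_\Omega$ for the solution of \eqref{eq:D} with $f=1$. Our main result, Theorem~\ref{thm:main}, contains the inequality
\begin{equation}\label{eq:core}
u_{(1-\lambda)\Omega_0+\lambda\Omega_1}\big((1-\lambda)x_0+\lambda x_1\big)^{1/\alpha}
\ \ge\ (1-\lambda)\,u_{\Omega_0}(x_0)^{1/\alpha}+\lambda\,u_{\Omega_1}(x_1)^{1/\alpha}
\end{equation}
for arbitrary bounded open sets $\Omega_i$, points $x_i\in\Omega_i$ and $\lambda\in(0,1)$. The following special case shows what the results say.

\begin{example}
Let $\cL=(-\Delta)^{\alpha/2}$ and let $\Omega$ be convex. Then $u_\Omega^{1/\alpha}$ is strictly concave, so $u_\Omega$ has exactly one critical point in $\Omega$. If $d\ge2$, no larger exponent works for all convex sets. The functional $\Omega\mapsto(\int u_\Omega)^{1/(d+\alpha)}$ is concave under Minkowski addition. Thus the theorems of Makar-Limanov, Kennington and Borell hold with $2$ replaced by $\alpha$.

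The theorem of Brascamp and Lieb does not. For every $\alpha\in(0,2)$ and $d\ge2$ there is a convex set whose ground state is not log-concave. For $d\ge3$ there is one whose ground state has a nonconvex superlevel set.
\end{example}

Here is how these results relate to earlier work. The boundary regularity of solutions of \eqref{eq:D} is well understood, see \cite{RS,GR}. Much less is known about their shape. The closest result is due to Kulczycki \cite{Ku}, who proved that $u_\Omega$ is concave for $\cL=(-\Delta)^{1/2}$ and $d=2$, by means of the harmonic extension. He conjectured that for $(-\Delta)^{\alpha/2}$, in every dimension, $u_\Omega$ is concave if $\alpha\le1$ and $u_\Omega^{1/\alpha}$ is concave if $\alpha>1$. To the best of our knowledge the other cases with $d\ge2$ were open. Inequality \eqref{eq:core} proves all of them, and for $\alpha<1$ it gives more than was conjectured. Novaga and Ruffini \cite{NR} proved a Brunn--Minkowski inequality for the capacity of $(-\Delta)^{1/2}$, again by harmonic extension. Log-concavity of the ground state was asked about in \cite{BKM}.

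The outer frame of our proof is the concavity maximum principle of Korevaar \cite{Ko} and Kennington \cite{Ken}; see also \cite{ALL,Co}. Running two processes at different spatial scales is an idea of Borell \cite{Bo00}. For nonlocal operators these arguments meet an obstacle: a jump may leave one set while the corresponding jump stays in the other, and a concave function extended by zero is no longer concave. We therefore do not compare individual jumps. We regard $\cL u(x)$ as a weighted volume of the subgraph of a power of $u$, and cut the subgraph into lines. Below the contact point the lines are horizontal; above it they are rays issuing from the contact point. The weight decreases along each line, so the one-dimensional Brunn--Minkowski inequality applies.

\begin{rem}
The argument uses the homogeneity of the kernel. We obtain no result for inhomogeneous kernels, and no Brunn--Minkowski inequality for the first eigenvalue or the capacity. Whether planar ground states have convex superlevel sets is also left open.
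\end{rem}

Section~\ref{sec:setup} fixes the operators and the notion of solution. Section~\ref{sec:point} contains the pointwise inequality behind all positive results. The elliptic theorems are proved in Section~\ref{sec:main}. Sections~\ref{sec:p} and~\ref{sec:para} treat the fractional $p$-Laplacian and the parabolic problem. Examples, counterexamples and a list of the conditions are collected in Section~\ref{sec:ex}.

\section{Operators and solutions}\label{sec:setup}

Let $\alpha\in(0,2)$, let $\sigma\ne0$ be a finite measure on $S^{d-1}$, and let $b\in\R^d$. We assume
\begin{equation}\label{S}\tag{S}
b=0\quad\text{if }\alpha\neq1,\qquad\qquad \int\theta\,\sigma(\mathrm d\theta)=0\quad\text{if }\alpha=1 .
\end{equation}
Set $\chi=0$ if $\alpha<1$, $\chi=\one_{(0,1]}$ if $\alpha=1$, and $\chi=1$ if $\alpha>1$. Define
\[
\cL u(x)=\int_{S^{d-1}}\int_0^\infty\big(u(x)-u(x+r\theta)+\chi(r)\,r\theta\cdot\nabla u(x)\big)\frac{\mathrm dr}{r^{1+\alpha}}\,\sigma(\mathrm d\theta)-b\cdot\nabla u(x).
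\]
The integral converges if $u$ is bounded, continuous and \emph{$C^{1,1}$ at $x$}, meaning that $u(x+h)=u(x)+\nabla u(x)\cdot h+O(|h|^2)$. For $\sigma=a\dd\theta$ and $b=0$ this is \eqref{eq:model}, provided $\alpha<1$ or $a$ is even. The operators $-\cL$ are the generators of the strictly $\alpha$-stable L\'evy processes $X$ with $\sigma\ne0$, see \cite[Section 14]{Sat}.

\begin{defi}
Let $\Omega$ be open and bounded, and let $\tau_\Omega=\inf\{t\ge0: X_t\notin\Omega\}$. For bounded Borel $f\ge0$, the solution of \eqref{eq:D} is
\[
G_\Omega f(x)=\E_x\int_0^{\tau_\Omega}f(X_t)\dd t .
\]
We write $u_\Omega=G_\Omega1$.
\end{defi}

The function $u_\Omega$ is positive on $\Omega$. It is bounded, because jumps longer than the diameter of $\Omega$ occur at a positive rate. For symmetric nondegenerate kernels and convex $\Omega$, the function $G_\Omega f$ is the variational solution of \cite{FKV}, see \cite[Section 4.4]{FOT}. The definition above also covers nonsymmetric kernels outside that framework.

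We need no regularity theory, only the following lemma. Let $\rho_\eps$ be a standard mollifier supported in $B_\eps$.

\begin{lem}\label{lem:moll}
Let $f\ge0$ be bounded and continuous on $\Omega$, and let $x\in\Omega'\Subset\Omega$ with $\Omega'$ open. Put $w_\eps=(G_{\Omega'}f)*\rho_\eps\in C_c^\infty(\R^d)$.
\begin{enumerate}
\item[(a)] If open sets $\Omega_n$ increase to $\Omega$, then $G_{\Omega_n}f\uparrow G_\Omega f$.
\item[(b)] $\cL w_\eps\le(f\one_{\Omega'})*\rho_\eps$ on $\R^d$, with equality at points $z$ with $\dist(z,\complement\Omega')>\eps$.
\item[(c)] $G_{\Omega'}f(x)\le\liminf_{\eps\to0}w_\eps(x)\le\limsup_{\eps\to0}w_\eps(x)\le G_\Omega f(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\tau=\lim\tau_{\Omega_n}\le\tau_\Omega$. By quasi-left-continuity, $X_{\tau_{\Omega_n}}\to X_\tau$ almost surely. Hence $X_\tau$ lies in none of the $\Omega_n$, and $\tau=\tau_\Omega$.

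(b) Let $T$ be the exit time of $X-X_0$ from $B_\delta$. The strong Markov property gives
\[
G_{\Omega'}f(z)\le \E_z\int_0^T(f\one_{\Omega'})(X_t)\dd t+\E_z\,G_{\Omega'}f(X_T),
\]
with equality if $B_\delta(z)\subset\Omega'$. Convolve with $\rho_\eps$ and compare with Dynkin's formula for $w_\eps$. This yields
\[
\E_z\int_0^T\big(\cL w_\eps-(f\one_{\Omega'})*\rho_\eps\big)(X_t)\dd t\le0,
\]
with equality if $\dist(z,\complement\Omega')>\eps+\delta$. The integrand is continuous. Divide by $\E T$ and let $\delta\to0$.

(c) We have $G_{\Omega'}f(x-y)=\E_x\int_0^{\tau_{\Omega'+y}}f(X_t-y)\dd t$. If $\Omega''\Subset\Omega'$ and $y$ is small, then $\Omega''\subset\Omega'+y\subset\Omega$. Since $f$ is uniformly continuous near $\overline{\Omega'}$,
\[
G_{\Omega''}f(x)-o(1)\le G_{\Omega'}f(x-y)\le G_\Omega f(x)+o(1)\qquad(y\to0).
\]
Now use (a).
\end{proof}

\section{A pointwise inequality}\label{sec:point}

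\subsection{Inequalities on the half-line}

In this subsection $\alpha>0$ is arbitrary, and $\mu_i>0$ are finitely many weights with $\sum\mu_i=1$. The first lemma is a form of a known inequality for unimodal measures, compare \cite{LMNZ}.

\begin{lem}\label{lem:bm}
Let $A,A_i\subset[0,\infty)$ be closed sets containing $0$, with $\sum\mu_iA_i\subset A$. Put $g=\one_A-\sum\mu_i\one_{A_i}$. If $\omega:(0,\infty)\to[0,\infty)$ is nonincreasing and $g\omega$ is integrable, then $\int g\omega\ge0$.
\end{lem}

\begin{proof}
The sets $A_i\cap[0,R]$ are compact and nonempty, and $\sum\mu_i(A_i\cap[0,R])\subset A\cap[0,R]$. The Brunn--Minkowski inequality on $\R$ gives $\int_0^Rg\ge0$ for all $R>0$. For $t>0$ the set $\{\omega>t\}$ is empty or an interval with left endpoint $0$, and $g$ is integrable on it. Hence $\int g\omega=\int_0^\infty\int_{\{\omega>t\}}g\dd r\dd t\ge0$.
\end{proof}

Let $H:[0,\infty)\to\R$ be continuous, nonincreasing, and $C^1$ on $(0,1)\cup(1,\infty)$. We consider the condition
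\begin{equation}\label{R}\tag{R}
r\mapsto r^{-\alpha}|H'(1+r)|\quad\text{is nonincreasing on }(0,\infty).
\end{equation}
The function $H(y)=1-y^q$ satisfies \eqref{R} if $0<q\le1+\alpha$.

\begin{lem}\label{lem:ray}
Assume \eqref{R}. Let $\varphi,\varphi_i:[0,\infty)\to[0,\infty)$ be continuous with $\varphi(0)=\varphi_i(0)=1$, and suppose that
\begin{equation}\label{eq:prof}
\varphi\Big(\sum\mu_ir_i\Big)\ge\sum\mu_i\varphi_i(r_i)\qquad\text{whenever }\varphi_i(r_i)>0\text{ for all }i .
\end{equation}
If $\int_0^\infty|H(\varphi)-H(\varphi_i)|\,r^{-1-\alpha}\dd r<\infty$ for all $i$, then
\[
\int_0^\infty\Big(\sum\mu_iH(\varphi_i(r))-H(\varphi(r))\Big)\frac{\mathrm dr}{r^{1+\alpha}}\ge0 .
\]
\end{lem}

\begin{proof}
Put $g(r,y)=\one_{\{\varphi(r)\ge y\}}-\sum\mu_i\one_{\{\varphi_i(r)\ge y\}}$. The integral in question equals
\[
\int_0^\infty\int_0^\infty g(r,y)\,|H'(y)|\,r^{-1-\alpha}\dd y\dd r .
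\]
This double integral converges absolutely, because $H$ is monotone and therefore $\int|g(r,y)||H'(y)|\dd y\le\sum\mu_i|H(\varphi(r))-H(\varphi_i(r))|$. We split it at $y=1$.

For $0<y<1$, the sets $A=\{\varphi\ge y\}$ and $A_i=\{\varphi_i\ge y\}$ contain $0$, and $\sum\mu_iA_i\subset A$ by \eqref{eq:prof}. Lemma~\ref{lem:bm} with $\omega(r)=r^{-1-\alpha}$ shows that the part $y<1$ is nonnegative.

In the part $y>1$ substitute $y=1+mr$. It becomes
\[
\int_0^\infty\int_0^\infty g(r,1+mr)\,\omega_m(r)\dd r\dd m,\qquad \omega_m(r)=r^{-\alpha}|H'(1+mr)| .
\]
By \eqref{R}, each $\omega_m$ is nonincreasing. The sets $A=\{r:\varphi(r)\ge1+mr\}$ and $A_i=\{r:\varphi_i(r)\ge1+mr\}$ contain $0$, and again $\sum\mu_iA_i\subset A$ by \eqref{eq:prof}. By Lemma~\ref{lem:bm} the inner integral is nonnegative for almost every $m$.
\end{proof}

\subsection{Contact points}

From now on $\lambda_0,\lambda_1>0$ and $\lambda_0+\lambda_1=1$. Let $S_0,S_1$ be compact. Let $V,v_0,v_1:\R^d\to[0,\infty)$ be bounded and continuous, with $v_i=0$ outside $S_i$. We say that these functions \emph{touch at} $(x_0,x_1)\in S_0\times S_1$ if
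\begin{equation}\label{T}\tag{T}
\begin{gathered}
V(\lambda_0y_0+\lambda_1y_1)\ge\lambda_0v_0(y_0)+\lambda_1v_1(y_1)\quad\text{for all }y_i\in S_i,\\
\text{and at }(x_0,x_1)\text{ both sides are equal and positive.}
\end{gathered}
\end{equation}
In this situation we put
\[
x=\lambda_0x_0+\lambda_1x_1,\qquad I=\{i:v_i(x_i)>0\},\qquad \mu_i=\lambda_iv_i(x_i)/V(x).
\]
Then $\sum_{i\in I}\mu_i=1$, and $x_i$ is an interior point of $S_i$ for $i\in I$. For $\theta\in S^{d-1}$ and $i\in I$ define the profiles
\begin{equation}\label{eq:profiles}
\varphi^\theta(r)=\frac{V(x+V(x)r\theta)}{V(x)},\qquad
\varphi_i^\theta(r)=\frac{v_i(x_i+v_i(x_i)r\theta)}{v_i(x_i)} .
\end{equation}
They satisfy \eqref{eq:prof}. To see this, use \eqref{T} with $y_i=x_i+v_i(x_i)r_i\theta$ for $i\in I$ and $y_i=x_i$ otherwise.

Suppose that $V$ is $C^{1,1}$ at $x$ and that $v_i$ is $C^{1,1}$ at $x_i$ for $i\in I$. Then \eqref{T} forces $\nabla v_i(x_i)=\nabla V(x)$. Consequently
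\begin{equation}\label{eq:second}
\varphi^\theta(r)-\varphi_i^\theta(r)=O(r^2)\qquad(r\to0),\quad\text{uniformly in }\theta .
\end{equation}

\begin{prop}\label{prop:point}
Assume \eqref{S} and \eqref{T}, and let $0<q\le1+\alpha$. Let $V$ be $C^{1,1}$ at $x$, and let $v_i$ be $C^{1,1}$ at $x_i$ for $i\in I$. Then
\[
V(x)^{1+\alpha-q}\,\cL(V^q)(x)\le\sum_{i\in I}\lambda_i\,v_i(x_i)^{1+\alpha-q}\,\cL(v_i^q)(x_i).
\]
\end{prop}

\begin{proof}
Let $H(y)=1-y^q$ and $\eta=\nabla V(x)$. Replacing $r$ by $V(x)r$ in the definition of $\cL$ gives
\[
V(x)^{\alpha-q}\cL(V^q)(x)=\int_{S^{d-1}}\int_0^\infty\big(H(\varphi^\theta(r))+q\chi(r)\,r\theta\cdot\eta\big)\frac{\mathrm dr}{r^{1+\alpha}}\,\sigma(\mathrm d\theta)-q\,b\cdot\eta .
\]
For $\alpha=1$ we have used that, by \eqref{S}, the cut-off radius in $\chi$ is irrelevant. The same formula holds for $v_i$ at $x_i$, with $\varphi_i^\theta$ and the same vector $\eta$. So the terms containing $\eta$ cancel in
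\[
\sum_{i\in I}\mu_i\,v_i(x_i)^{\alpha-q}\cL(v_i^q)(x_i)-V(x)^{\alpha-q}\cL(V^q)(x).
\]
By \eqref{eq:second}, Lemma~\ref{lem:ray} applies for each $\theta$ and shows that this difference is nonnegative. Multiply by $V(x)$.
\end{proof}

\section{Concavity and the Brunn--Minkowski inequality}\label{sec:main}

\subsection{Comparison on Minkowski combinations}

For $1\le\beta<\infty$ put $M_\beta(c_0,c_1)=(\lambda_0c_0^\beta+\lambda_1c_1^\beta)^{1/\beta}$, and let $M_\infty$ be the maximum. Let $\Omega_0,\Omega_1,\Omega$ be bounded open sets with $\lambda_0\Omega_0+\lambda_1\Omega_1\subset\Omega$. Let $f_0,f_1,f\ge0$ be bounded continuous functions on these sets such that
\begin{equation}\label{M}\tag{M$_\beta$}
f(\lambda_0x_0+\lambda_1x_1)\ge M_\beta\big(f_0(x_0),f_1(x_1)\big)\qquad\text{for all }x_i\in\Omega_i .
\end{equation}

\begin{thm}\label{thm:main}
Assume \eqref{S} and \eqref{M} for some $\beta\in[1,\infty]$. Put $q=\alpha+1/\beta$. Then, for all $x_i\in\Omega_i$,
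\[
G_\Omega f(\lambda_0x_0+\lambda_1x_1)^{1/q}\ge\lambda_0\,G_{\Omega_0}f_0(x_0)^{1/q}+\lambda_1\,G_{\Omega_1}f_1(x_1)^{1/q}.
\]
\end{thm}

The choice $f_0=f_1=f=1$ and $\beta=\infty$ gives \eqref{eq:core}.

\begin{proof}
\textbf{Step 1: Regularization.} Take open sets $\Omega_i'\Subset\Omega_i$ and compact sets $S_i\subset\Omega_i$ that contain $\overline{\Omega_i'}$ in their interior. Put $S=\lambda_0S_0+\lambda_1S_1$, and take an open set $\Omega'$ with $S\subset\Omega'\Subset\Omega$. For $\delta>0$ and small $\eps>0$ define
\[
w_i=(G_{\Omega_i'}f_i)*\rho_\eps,\qquad U=\big(G_{\Omega'}(f+\delta)\big)*\rho_\eps .
\]
Then $w_i=0$ outside $S_i$, and $U>0$ on $S$. Write $F_i=f_i*\rho_\eps$ on $S_i$ and $F=f*\rho_\eps$ on $S$. By Lemma~\ref{lem:moll}(b),
\[
\cL w_i\le F_i\quad\text{on }S_i,\qquad\qquad \cL U=F+\delta\quad\text{on }S .
\]
Since $M_\beta$ is a norm, Minkowski's inequality shows that $F_0,F_1,F$ satisfy \eqref{M} for $x_i\in S_i$.

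\textbf{Step 2: The maximum principle.} Put $v_i=w_i^{1/q}$, and let
\[
m=\max_{y_i\in S_i}\ \frac{\lambda_0v_0(y_0)+\lambda_1v_1(y_1)}{U(\lambda_0y_0+\lambda_1y_1)^{1/q}} .
\]
We claim that $m\le1$, and may assume $m>0$. Then $V=mU^{1/q}$, $v_0$ and $v_1$ touch at a maximum point $(x_0,x_1)$. Each of these functions is smooth where it is positive, and $1+\alpha-q=1-1/\beta\ge0$. Proposition~\ref{prop:point} and H\"older's inequality give
\begin{align*}
V(x)^{1-1/\beta}\,m^q\,(F(x)+\delta)&\le\sum_{i\in I}\lambda_i\,v_i(x_i)^{1-1/\beta}F_i(x_i)\\
&\le V(x)^{1-1/\beta}M_\beta\big(F_0(x_0),F_1(x_1)\big)\le V(x)^{1-1/\beta}F(x).
\end{align*}
Hence $m\le1$.

\textbf{Step 3: Passing to the limit.} Let $\eps\to0$. By Step 2 and Lemma~\ref{lem:moll}(c),
\[
\big(G_\Omega(f+\delta)\big)(\lambda_0y_0+\lambda_1y_1)^{1/q}\ge\sum_{i=0,1}\lambda_i\,G_{\Omega_i'}f_i(y_i)^{1/q}\qquad(y_i\in\Omega_i').
\]
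Finally let $\delta\to0$ and $\Omega_i'\uparrow\Omega_i$, using Lemma~\ref{lem:moll}(a).
\end{proof}

\subsection{Concavity of solutions}

\begin{thm}\label{thm:concave}
Assume \eqref{S}, and let $\Omega$ be open, bounded and convex.
\begin{enumerate}
\item[(i)] $u_\Omega^{1/\alpha}$ is concave in $\Omega$. In particular, $u_\Omega$ is concave if $\alpha\le1$.
\item[(ii)] If $f\ge0$ and $f^\beta$ is concave for some $\beta\in[1,\infty)$, then $(G_\Omega f)^{\beta/(1+\alpha\beta)}$ is concave.
\item[(iii)] If $0<\kappa\le1/(1+\alpha)$ and $u$ is the largest bounded nonnegative solution of $u=G_\Omega(u^\kappa)$, then $u^{(1-\kappa)/\alpha}$ is concave.
\item[(iv)] If $\cL=(-\Delta)^{\alpha/2}$, then $u_\Omega^{1/\alpha}$ is strictly concave, and $u_\Omega$ has exactly one critical point in $\Omega$.
\end{enumerate}
\end{thm}

\begin{proof}
Parts (i) and (ii) are Theorem~\ref{thm:main} with $\Omega_0=\Omega_1=\Omega$ and $f_0=f_1=f$.

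For (iii), let $u_0$ be the constant $\|u_\Omega\|_\infty^{1/(1-\kappa)}$ and put $u_{n+1}=G_\Omega(u_n^\kappa)$. The sequence decreases and dominates every bounded nonnegative solution, so it converges to $u$. Put $q=\alpha/(1-\kappa)$ and $\beta=1/(\kappa q)$. Then $\beta\ge1$ and $\alpha+1/\beta=q$. By (ii) and induction, every $u_n^{1/q}$ is concave.

In (iv), $u_\Omega$ is real analytic in $\Omega$ and tends to zero at $\partial\Omega$. If $u_\Omega^{1/\alpha}$ were affine on a segment, it would be affine on the whole chord of $\Omega$ containing that segment, and hence zero there. So it is strictly concave, and its only critical point is its maximum point.
\end{proof}

\subsection{Torsional rigidity}

Put $\mathcal T(\Omega)=\int_\Omega u_\Omega$. For symmetric kernels, this is the best constant in the $L^1$ version of the Poincar\'e--Friedrichs inequality.

\begin{thm}
Assume \eqref{S}. For nonempty bounded open sets $\Omega_0,\Omega_1$,
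\[
\mathcal T(\lambda_0\Omega_0+\lambda_1\Omega_1)^{1/(d+\alpha)}\ge\lambda_0\,\mathcal T(\Omega_0)^{1/(d+\alpha)}+\lambda_1\,\mathcal T(\Omega_1)^{1/(d+\alpha)} .
\]
If the sets are convex, equality holds if and only if they are homothetic.
\end{thm}

\begin{proof}
Let $\gamma>0$, and let $h,h_0,h_1\ge0$ have positive finite integrals. Suppose that $h(\lambda_0x_0+\lambda_1x_1)^\gamma\ge\sum\lambda_ih_i(x_i)^\gamma$ whenever $h_0(x_0)h_1(x_1)>0$. The Borell--Brascamp--Lieb inequality \cite{Bo75,BL} states that then
\[
\Big(\int h\Big)^{\gamma/(1+d\gamma)}\ge\sum\lambda_i\Big(\int h_i\Big)^{\gamma/(1+d\gamma)} .
\]
By a theorem of Dubuc \cite{Du}, equality forces $\{h_0>0\}$ and $\{h_1>0\}$ to be homothetic up to null sets. Apply this to \eqref{eq:core} with $\gamma=1/\alpha$. Conversely, homothetic convex sets give equality, since $\mathcal T(z+R\Omega)=R^{d+\alpha}\mathcal T(\Omega)$.
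\end{proof}

\section{The fractional $p$-Laplacian}\label{sec:p}

Lemma~\ref{lem:ray} does not use linearity. Let $0<s<1$ and
\begin{equation}\label{eq:range}
\frac2{2-s}<p\le\frac2{1-s}.
\end{equation}
With $J(a)=|a|^{p-2}a$, put
\[
\cL_pu(x)=\mathrm{p.v.}\int_{\R^d}\frac{J(u(x)-u(y))}{|x-y|^{d+sp}}\dd y .
\]
Let $\nu=\min(p,2p-2)$, so that $\nu>sp$. If $u$ is $C^{1,1}$ at $x$, the values of the numerator at $y=x+h$ and $y=x-h$ add up to $O(|h|^\nu)$. Thus $\cL_pu(x)$ exists.

We use the standard notion of viscosity solution \cite{KKL}. If a $C^2$ function touches $u$ from above (below) at $x\in\Omega$, and $u$ is replaced by it in a small ball around $x$, then $\cL_p$ of the resulting function at $x$ is at most (at least) $1$. On convex sets the weak solution is continuous on $\R^d$ \cite{KKP} and is a viscosity solution \cite{BM}. The next theorem is the nonlocal counterpart of a result of Sakaguchi \cite{Sak}.

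\begin{thm}\label{thm:p}
Assume \eqref{eq:range}, and let $\Omega$ be open, bounded and convex. Let $u\in C(\R^d)$ be a viscosity solution of $\cL_pu=1$ in $\Omega$ with $u=0$ on $\complement\Omega$. Then $u>0$ in $\Omega$, and $u^{(p-1)/(sp)}$ is concave in $\Omega$.
\end{thm}

\begin{proof}
At a nonpositive minimum in $\Omega$, a constant test function would give $0\ge1$. So $u>0$ in $\Omega$. In this proof put $\alpha=sp$, $q=\alpha/(p-1)$ and $H(y)=J(1-y^q)$.

\textbf{Step 1: Condition \eqref{R}.} Let $\zeta=r/(1+r)$ and $E=qr(1+r)^{q-1}/((1+r)^q-1)$. Then
\[
r\frac{\mathrm d}{\mathrm dr}\log\big(r^{-\alpha}|H'(1+r)|\big)=(q-1)\zeta+(p-2)E-\alpha .
\]
We check that the right-hand side is nonpositive.
\begin{itemize}
\item If $p\le2$, use $E\ge q\zeta$. This gives the bound $(\alpha-1)\zeta-\alpha<0$.
\item If $p>2$ and $q\ge1$, use $E\le q$. This gives the bound $q-1+(p-2)q-\alpha=-1$.
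\item If $p>2$ and $q<1$, the mean value theorem gives $E\le1$. This gives the bound $p-2-sp$, which is nonpositive by \eqref{eq:range}.
\end{itemize}

\textbf{Step 2: The pointwise inequality.} Assume \eqref{T} and the $C^{1,1}$ hypotheses of Proposition~\ref{prop:point}. Since $q(p-1)=\alpha$, the profiles \eqref{eq:profiles} satisfy
\[
\cL_p(V^q)(x)=\lim_{\delta\to0}\int_{S^{d-1}}\int_\delta^\infty H(\varphi^\theta(r))\frac{\mathrm dr}{r^{1+\alpha}}\dd\theta ,
\]
and likewise for $v_i$. By \eqref{eq:second}, $H(\varphi^\theta)-H(\varphi_i^\theta)=O(r^\nu)$. Lemma~\ref{lem:ray} therefore gives
\begin{equation}\label{eq:ppoint}
\cL_p(V^q)(x)\le\sum_{i\in I}\mu_i\,\cL_p(v_i^q)(x_i).
\end{equation}

\textbf{Step 3: The maximum principle.} We may assume $0\in\Omega$. Fix $1<R'<R$ and let $S=R'\overline\Omega$. The function $u_R(y)=R^qu(y/R)$ is a viscosity solution in $R\Omega\supset S$. Define
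\[
w(y)=\max_z\big(u(y+z)-|z|^2/\eps\big),\qquad U(y)=\min_z\big(u_R(y+z)+|z|^2/\eps\big).
\]
Then $w\ge u$ and $0\le U\le u_R$. For small $\eps$ we have $w=0$ outside $S$ and $U>0$ on $S$. At every point, $w$ is touched from below by a paraboloid and $U$ is touched from above by one.

Suppose that $w(y)>0$ and that $w$ is $C^{1,1}$ at $y$. For the optimal $z$ we have $y+z\in\Omega$, and $u(\cdot+z)-|z|^2/\eps$ touches $w$ from below at $y$, globally. Test with a paraboloid lying above $w$ on a ball around $y$, and shrink the ball. This gives $\cL_pw(y)\le1$. In the same way, $\cL_pU(y)\ge1$ at points $y\in S$ where $U$ is $C^{1,1}$.

Let $v_0=v_1=w^{1/q}$ and $S_0=S_1=S$, and define $m>0$ as in the proof of Theorem~\ref{thm:main}. Then $V=mU^{1/q}$, $v_0$, $v_1$ touch at some $(x_0,x_1)$. For $i\in I$ and small $h$, \eqref{T} gives
\[
V(x+\lambda_ih)-V(x)\ge\lambda_i\big(v_i(x_i+h)-v_i(x_i)\big).
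\]
Hence $V$ at $x$ and $v_i$ at $x_i$ are touched by smooth functions from both sides, so they are $C^{1,1}$ there. Now \eqref{eq:ppoint} yields $m^\alpha\le m^\alpha\cL_pU(x)\le1$. Thus
\[
u_R(\lambda_0y_0+\lambda_1y_1)^{1/q}\ge\lambda_0u(y_0)^{1/q}+\lambda_1u(y_1)^{1/q}\qquad(y_i\in\Omega).
\]
Let $R\downarrow1$.
\end{proof}

\section{The parabolic problem}\label{sec:para}

We return to the linear operators of Section~\ref{sec:setup}. The solution of $\partial_tu+\cL u=1$ in $\Omega\times(0,\infty)$ with zero initial and complement data is
\[
u_\Omega(x,t)=\E_x\min(\tau_\Omega,t).
\]
We set $u_\Omega(x,t)=0$ for $t\le0$. For the heat equation, results of the following type are found in \cite{IS}.

\begin{thm}\label{thm:para}
Assume \eqref{S}, and put $q=\max(1,\alpha)$. Let $\Omega_0,\Omega_1$ be open and bounded, and let $\Omega=\lambda_0\Omega_0+\lambda_1\Omega_1$. Then, for $x_i\in\Omega_i$ and $s_i>0$,
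\[
u_\Omega\big(\lambda_0x_0+\lambda_1x_1,(\lambda_0s_0+\lambda_1s_1)^q\big)^{1/q}\ge\sum_{i=0,1}\lambda_i\,u_{\Omega_i}(x_i,s_i^q)^{1/q}.
\]
In particular, $(x,s)\mapsto u_\Omega(x,s^q)^{1/q}$ is concave if $\Omega$ is convex.
\end{thm}

\begin{proof}
Choose $\Omega_i',S_i,S,\Omega'$ as in the proof of Theorem~\ref{thm:main}. Let $\rho_\eps$ now be a mollifier in $(x,t)$, and put
\[
w_i(x,t)=(u_{\Omega_i'}*\rho_\eps)(x,t-\eps),\qquad U(x,t)=(u_{\Omega'}*\rho_\eps)(x,t+2\eps).
\]
The proof of Lemma~\ref{lem:moll} applies to the process $r\mapsto(X_r,t-r)$, with $T$ replaced by $\min(T,\delta)$. For small $\eps$ it gives $\partial_tw_i+\cL w_i\le1$ everywhere and $\partial_tU+\cL U=1$ on $S\times[0,\infty)$. Also $U>0$ on this set, $w_i(\cdot,0)=0$, and both $\partial_tw_i$ and $\partial_tU$ take values in $[0,1]$.

Put $v_i(x,s)=w_i(x,s^q)^{1/q}$ and fix $\bar s>0$. Let $m$ be the maximum of
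\[
\frac{\lambda_0v_0(x_0,s_0)+\lambda_1v_1(x_1,s_1)}{U(x,s^q)^{1/q}},\qquad (x,s)=\lambda_0(x_0,s_0)+\lambda_1(x_1,s_1),
\]
over $x_i\in S_i$ and $s_i\in[0,\bar s]$. By the limit argument of Theorem~\ref{thm:main}, it suffices to show $m\le1$. Assume $m>0$, put $V(x,s)=mU(x,s^q)^{1/q}$, and evaluate all functions at a maximum point.

With the times frozen, \eqref{T} holds. For $i\in I$ we have $s_i>0$. Decreasing $s_i$ is therefore admissible, which gives
\[
\partial_sv_i\ge c:=\partial_sV\ge0 .
\]

Let $\alpha\ge1$. Then $\partial_tw_i=(v_i/s_i)^{\alpha-1}\partial_sv_i$ and $m^\alpha\partial_tU=(V/s)^{\alpha-1}c$. The function $(v,s)\mapsto v^\alpha s^{1-\alpha}$ is convex, homogeneous of degree one, and nonincreasing in $s$. Hence
\[
Vm^\alpha\partial_tU=cV^\alpha s^{1-\alpha}\le c\sum_{i\in I}\lambda_iv_i^\alpha s_i^{1-\alpha}\le\sum_{i\in I}\lambda_iv_i\,\partial_tw_i .
\]
Adding the inequality of Proposition~\ref{prop:point} with $q=\alpha$, we obtain $Vm^\alpha\le V$.

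Let $\alpha<1$. Then $c\le\partial_tw_i\le1$, and so $\cL w_i\le1-c$. Proposition~\ref{prop:point} with $q=1$ gives
\[
V^\alpha\cL V\le(1-c)\sum_{i\in I}\lambda_iv_i^\alpha\le(1-c)V^\alpha .
\]
Thus $m=\cL V+c\le1$.
\end{proof}

\section{Examples and counterexamples}\label{sec:ex}

\subsection{Kernels}

Sections~\ref{sec:main} and~\ref{sec:para} apply to each of the following.
\begin{enumerate}
\item The kernel $|x-y|^{-d-\alpha}$ of the fractional Laplacian.
\item The kernels $|x-y|^{-d-\alpha}\one_{\mathcal C}(x-y)$, where $\mathcal C$ is an open double cone.
\item The same kernels with an arbitrary open cone $\mathcal C$, if $\alpha\ne1$. For $\alpha>1$ the compensator is included. The half-space case is Example (10) of \cite{FKV}, where the antisymmetric part is too large for the theory developed there.
\item The operator $\sum_{j}(-\partial_j^2)^{\alpha/2}$, for which $\sigma$ is atomic.
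\end{enumerate}

\subsection{Optimality of the exponent}

From now on $\cL=(-\Delta)^{\alpha/2}$ and $d\ge2$. We write points as $(x,z)\in\R^{d-1}\times\R$. For a bounded open convex set $D\subset\R^{d-1}$ containing $0$, define the double cone
\[
\Omega(D,M)=\{(x,z):|z|<M,\ x\in(1-|z|/M)D\}.
\]
Narrow cones were used for a similar purpose in \cite{Ku}.

\begin{prop}
If $\gamma>1/\alpha$, then $u_{\Omega(B_1,M)}^\gamma$ is not concave for large $M$.
\end{prop}

\begin{proof}
By scaling, the mean exit time from $B_r\times\R$, starting on the axis, is $cr^\alpha$ with $0<c<\infty$. Fix $|y|<1$ and $r<1-|y|<r'$. In any slab of fixed width around $z=My$, the set $\Omega(B_1,M)$ lies between $B_r\times\R$ and $B_{r'}\times\R$ once $M$ is large. All exit times are dominated by that of $B_1\times\R$. Hence $u_{\Omega(B_1,M)}(0,My)\to c(1-|y|)^\alpha$. The function $(1-|y|)^{\alpha\gamma}$ is strictly convex on $(0,1)$.
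\end{proof}

\subsection{Ground states}

The ground state of a bounded convex set is the positive, $L^2$-normalized minimizer of $\int|\xi|^\alpha|\hat u|^2$ among functions vanishing outside the set. It is unique, and continuous in the set. We write $P_t$ for the semigroup of $X$.

\begin{thm}\label{thm:ground}
Let $\alpha\in(0,2)$.
\begin{enumerate}
\item[(i)] If $d\ge2$, there is a bounded convex set whose ground state is not log-concave.
\item[(ii)] If $d\ge3$, there is a bounded convex set whose ground state has a nonconvex superlevel set.
\end{enumerate}
\end{thm}

\begin{proof}
Let $a$ and $\Lambda$ be the ground state and first eigenvalue of $D$. Let $\phi$ and $\Lambda_M$ be those of $\Omega(D,M)$. Denote the Fourier variables by $(\xi,\zeta)$. Applying the eigenvalue inequality on each slice $z=\mathrm{const}$ gives
\begin{equation}\label{eq:slice}
\Lambda_M\ge\int|\xi|^\alpha|\hat\phi|^2\ge\Lambda\int(1-|z|/M)^{-\alpha}\phi^2\ge\Lambda+\frac{\alpha\Lambda}M\int|z|\phi^2 .
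\end{equation}

\textbf{Proof of (i).} Take $D=B_1$ and $M$ large. Use the test function $a(x/(1-M^{-1/2}))\,\psi(z/\sqrt M)$ with $\psi\in C_c^\infty(-1,1)$, together with $(|\xi|^2+\zeta^2)^{\alpha/2}\le|\xi|^\alpha+|\zeta|^\alpha$. This gives $\Lambda_M\le\Lambda+CM^{-\delta}$, where $\delta=\min(1,\alpha)/2$. By \eqref{eq:slice}, $\int|z|\phi^2\le CM^{1-\delta}$.

Suppose that $\phi$ is log-concave. Under a log-concave probability measure, $|z|$ exceeds $t$ times its mean with probability at most $Ce^{-ct}$ (Borell's lemma \cite{Bo74}). Therefore
\begin{equation}\label{eq:exp}
\int_{\{z>M/4\}}\phi^2\le C\exp(-cM^\delta).
\end{equation}

On the other hand, let $Q\subset\Omega(B_1,M)$ be the ball of radius $1/8$ centred at $(0,M/2)$. Let $0\le\eta\in C_c^\infty(Q)$ be a translate of a fixed bump function. Then $\cL\eta\le C$ on $Q$, and $\cL\eta\le-cM^{-d-\alpha}$ on $\Omega(B_1,M)\setminus Q$. Since $\int\phi\,\cL\eta=\Lambda_M\int\phi\eta\ge0$, we obtain $\int_Q\phi\ge cM^{-d-\alpha}\int\phi$. Moreover $\phi\le e^{\Lambda_M}P_1\phi\le C$, so $\int\phi\ge1/C$. Hence $\int_Q\phi^2\ge cM^{-2d-2\alpha}$. For large $M$ this contradicts \eqref{eq:exp}.

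\textbf{Proof of (ii).} By (i) we can fix $D\subset\R^{d-1}$ such that $a$ is not log-concave. Put $M=\eps^{-3}$ and $\Phi_\eps(x,z)=\eps^{-1/2}\phi(x,z/\eps)$. Suppose that every $\Phi_\eps$ has convex superlevel sets.

\emph{Step 1: The limit is a product.} In the new variables the energy is $\mathcal E_0+\eps^2\mathcal R_\eps$, where $\mathcal E_0$ and $\mathcal R_\eps$ are the forms with symbols $|\xi|^\alpha$ and
\[
m_\eps=\eps^{-2}\big((|\xi|^2+\eps^2\zeta^2)^{\alpha/2}-|\xi|^\alpha\big).
\]
As $\eps\downarrow0$, $m_\eps$ increases to $m_0=\frac\alpha2|\xi|^{\alpha-2}\zeta^2$. Since $\hat a$ is bounded and square integrable, and $d-1\ge2$,
\[
A:=\frac\alpha2\int|\xi|^{\alpha-2}|\hat a|^2\dd\xi\in(0,\infty).
\]
For $K>0$ and $0\le\psi\in C_c^\infty(-K,K)$, the function
\[
\Psi_\eps(x,z)=a(x/\varrho)\,\psi(z),\qquad \varrho=1-K\eps^2,
\]
is an admissible test function when $\eps$ is small. It shows that $\Lambda_M\le\Lambda+C\eps^2$. Together with \eqref{eq:slice} we get
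\[
\mathcal E_0(\Phi_\eps)\to\Lambda,\qquad\qquad \int|z|\Phi_\eps^2+\mathcal R_\eps(\Phi_\eps)\le C .
\]
The symbol $m_\eps$ decreases in $|\xi|$ and increases in $|\zeta|$. So these bounds make both $\Phi_\eps^2$ and $|\hat\Phi_\eps|^2$ tight as $\eps\to0$. Along a sequence, $\Phi_\eps$ converges in $L^2$ and almost everywhere to some $\Phi\ge0$ of norm one, supported in $\overline D\times\R$.

By Fatou's lemma, $\mathcal E_0(\Phi)\le\Lambda$ and $\int m_0|\hat\Phi|^2<\infty$. The first bound and the simplicity of $\Lambda$ give $\Phi(x,z)=a(x)g(z)$. The second gives $g\in H^1(\R)$. Thus $\Phi$ is continuous on $D\times\R$, and as an almost everywhere limit it has convex superlevel sets there.

\emph{Step 2: $g$ is positive.} In $\R^{d-1}$ we have $a\le e^{\Lambda t}P_ta$. Hence the energy pairing of $a$ with any $w\ge0$ of finite energy is at most $\Lambda\int aw$. After scaling and integrating in $z$, this gives
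\[
\mathcal E_0(\Phi_\eps,\Psi_\eps)\le\Lambda\varrho^{-\alpha}\int\Phi_\eps\Psi_\eps .
\]
Test the eigenvalue equation with $\Psi_\eps$ and use $\Lambda_M\ge\Lambda$. We obtain
\[
\mathcal R_\eps(\Phi_\eps,\Psi_\eps)\ge-C_K\int\Phi_\eps\Psi_\eps .
\]
In $L^2$, the functions $\sqrt{m_\eps}\,\hat\Phi_\eps$ converge weakly to $\sqrt{m_0}\,\hat a\hat g$, and $\sqrt{m_\eps}\,\hat\Psi_\eps$ converge strongly to $\sqrt{m_0}\,\hat a\hat\psi$. So $A\int g'\psi'+C_K\int g\psi\ge0$. This means $-Ag''+C_Kg\ge0$ in $(-K,K)$. Since $K$ is arbitrary and $g\not\equiv0$, the strong maximum principle gives $g>0$ on $\R$.

\emph{Step 3: The contradiction.} What remains is a special case of a theorem of Debreu and Koopmans \cite{DK}; we give a direct proof. Choose $x_0,x_1\in D$ and numbers $\ell\in\R$, $\delta\ge0$, $\kappa>0$ such that
\[
a(x_0)=e^{\ell+\delta},\qquad a(x_1)=e^{\ell-\delta},\qquad a\big(\tfrac{x_0+x_1}2\big)=e^{\ell-\kappa}.
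\]
For large $y$ put $Z(y)=\max\{z:g(z)\ge e^{-y}\}$. The function $Z$ is finite because $g$ vanishes at infinity. It is nondecreasing, and it tends to infinity because $g>0$.

The points $(x_0,Z(y+\delta))$ and $(x_1,Z(y-\delta))$ lie in $\{\Phi\ge e^{\ell-y}\}$, and so does their midpoint. Hence $Z(y+\delta)+Z(y-\delta)\le2Z(y-\kappa)$, that is,
\[
2\big(Z(y)-Z(y-\kappa)\big)\le2Z(y)-Z(y+\delta)-Z(y-\delta).
\]
Integrate over $y_0<y<Y$. With a constant $C$ independent of $Y$,
\[
2\int_{Y-\kappa}^YZ\le C+\int_{Y-\delta}^YZ-\int_Y^{Y+\delta}Z\le C .
\]
This is impossible as $Y\to\infty$.
\end{proof}

The table lists the conclusions for bounded convex sets.

\begin{center}
\begin{tabular}{llll}
\toprule
Equation & Concave function & Hypothesis & Theorem\\
\midrule
$\cL u=1$ & $u^{1/\alpha}$ & $0<\alpha<2$ & \ref{thm:concave}\\
$\cL u=f$ & $u^{\beta/(1+\alpha\beta)}$ & $f^\beta$ concave, $\beta\ge1$ & \ref{thm:concave}\\
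$\cL u=u^\kappa$ & $u^{(1-\kappa)/\alpha}$ & $0<\kappa\le1/(1+\alpha)$ & \ref{thm:concave}\\
$\cL_pu=1$ & $u^{(p-1)/(sp)}$ & \eqref{eq:range} & \ref{thm:p}\\
$\partial_tu+\cL u=1$ & $u(x,s^q)^{1/q}$ & $q=\max(1,\alpha)$ & \ref{thm:para}\\
$(-\Delta)^{\alpha/2}u=\Lambda u$ & none in general & $d\ge3$ & \ref{thm:ground}\\
\bottomrule
\end{tabular}
\end{center}

\subsection*{List of conditions}
Condition \eqref{S} is stated in Section~\ref{sec:setup}, conditions \eqref{R} and \eqref{T} in Section~\ref{sec:point}, and condition \eqref{M} in Section~\ref{sec:main}.

\end{document}
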